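\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\mbb}{\mathbb}
\newcommand{\Z}{\mbb{Z}}
\newcommand{\T}{\mbb{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\title{Exponential sums below $L^1$ and short generating functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the exponential sums of a family of finite sets of integers are bounded in $L^p$
for one, or equivalently for every, $0<p<1$ if and only if the sets have
rational generating functions of bounded length with binomial denominators.
They are bounded in weak $L^1$ if and only if the sets are signed sums of
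boundedly many arithmetic progressions.
\end{abstract}

\section{Introduction}

Let $A$ be a non-empty finite subset of $\Z^n$ and $f_A=\sum_{\gamma\in A}x^{\gamma}$
its exponential sum, a function on the torus $\T^n$
(the main case is $n=1$, and no constant in this paper depends on $n$).
We would like to describe $A$ when $f_A$ is small on average.
The starting point is Cohen's theorem \cite{Co} that
$\|f_A\|_1$ tends to infinity with $|A|$.
Littlewood's conjecture $\|f_A\|_1\gg \log |A|$ was proved by Konyagin \cite{Ko} and by
McGehee, Pigno and Smith \cite{MPS}.
The inverse Littlewood problem (cf.\ \cite[\S 4.3]{Gr}) concerns the sets $A\subset \Z$ with
$\|f_A\|_1\le K\log |A|$.
Bloom and Green \cite{BG} found long arithmetic progressions in such sets.
Very recently Alsalem \cite[Theorem 3.15]{Al} showed that their indicator functions agree,
off a small exceptional set, with signed sums of boundedly many progressions (see also \cite{SL}).

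For exponents $p<1$ the situation changes, because the $L^p$ norm of an arithmetic progression
stays bounded as its length grows. The inverse problem then takes the following form.

\begin{question}
Let $0<p<1$. For which families of finite sets $A$ is $\|f_A\|_p$ bounded?
Does the answer depend on $p$?
\end{question}

\noindent
We know of no earlier answer to either part.
The results on $L^1$ do not apply, since interpolation from a bound for $\|f_A\|_p$ gives only
$\|f_A\|_1\ll |A|^{1-p}$.
There are also new examples. One is a two-dimensional progression (Remark \ref{examples}).
Another is the set $A$ of positive integers outside the semigroup generated by two coprime integers
$a,b\ge 2$, for which
$$
f_A=\frac{1}{1-x}-\frac{1-x^{ab}}{(1-x^a)(1-x^b)}.
$$
Expressions of this shape are the short rational generating functions of the theory of lattice points
(cf.\ \cite{BW}, \cite{NP}).

In this paper we answer the question by showing that such expressions account for all examples.
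It is enough to assume a bound for
$m^+(f)=\int \log^+|f|\,d\mu$, which is at most $p^{-1}\log (1+\|f\|_p^p)$ for every $p>0$
by Jensen's inequality.

\begin{theorem}
\label{main}
For a family $\mathcal{A}$ of non-empty finite sets, each contained in some $\Z^n$,
the following are equivalent.
\begin{itemize}
\item[{\rm (a)}] $m^+(f_A)$ is bounded on $\mathcal{A}$.
\item[{\rm (b)}] $\|f_A\|_p$ is bounded on $\mathcal{A}$ for some $0<p<1$.
\item[{\rm (c)}] $\|f_A\|_p$ is bounded on $\mathcal{A}$ for every $0<p<1$.
\item[{\rm (d)}] There is an integer $k$ such that, for every $A\in \mathcal{A}$, we can write
$$
f_A=\frac{\pm x^{a_1}\pm \cdots \pm x^{a_t}}{(1-x^{b_1})\cdots (1-x^{b_r})}
\qquad (r,t\le k,\quad a_i,b_j\in \Z^n,\quad b_j\not=0).
$$
\end{itemize}
If $m^+(f_A)\le T$ on $\mathcal{A}$, then {\rm (d)} holds with
$k\le \exp \exp (Ce^{32T})$ for an absolute constant $C$.
\end{theorem}

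\noindent
The implication from (b) to (c) is a reverse H\"older principle for exponential sums.
The proof also shows that sets as in the theorem satisfy $\|f_A\|_1\ll (\log |A|)^{O(1)}$.
In addition it extends Cohen's theorem to every $p>0$ once long progressions are excluded:
$\|f_A\|_p$ tends to infinity with $|A|$ if $A$ has no progression of a given length.
For large sets without three-term progressions we get
$\|f_A\|_p\gg (\log \log |A|)^{1/32}$ (Proposition \ref{AP}).

The strongest norm of this scale which is bounded on progressions is
the weak $L^1$ norm $\|f\|_{1,\infty}=\sup_{\lambda>0}\lambda\,\mu\{|f|>\lambda\}$.
At this endpoint only the obvious examples remain.

\begin{theorem}
\label{weak}
For every $M>0$ there is an integer $k$ with the following property.
If $A\subset \Z^n$ is a non-empty finite set with $\|f_A\|_{1,\infty}\le M$, then
$$
1_A=\pm 1_{D_1}\pm \cdots \pm 1_{D_t}
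$$
for some $t\le k$ and some finite arithmetic progressions $D_1,\dots ,D_t$.
Conversely, an identity of this form implies $\|f_A\|_{1,\infty}\le t^2$.
\end{theorem}

\noindent
The hypothesis implies $\|f_A\|_1\le 1+M\log |A|$, so for $n=1$ the results of \cite{Al} and \cite{SL}
give such a formula outside an exceptional set. In Theorem \ref{weak} the formula is exact, as in the
quantitative idempotent theorem of Green and Sanders \cite{GS}, and it characterizes the hypothesis.
Our proof of Theorem \ref{weak} passes to a limit and gives no explicit $k$.

The proofs rest on two older ideas.
The first is the determinant argument of Salem \cite{Sa} and Cantor \cite{Ca}, which shows that
a power series with integer coefficients and bounded characteristic in the unit disc is rational.
We replace the interval of exponents in that argument by a set of bounded size adapted to $f_A$.
This gives a relation $Qf_A=P$ in which $P$ and $Q$ have few terms.
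(Bounded multipliers with one-sided spectrum, like the one we use, are also central to \cite{MPS}.)
The second is the dilation argument of Kari and Szabados \cite{KS}, based on the Frobenius congruence,
which lets us replace $Q$ by a product of binomials.

\vspace{5mm}
\noindent
{\bf Notation :}
We write $\T^n=\{x\in \mbb{C}^n \mid |x_1|=\cdots =|x_n|=1\}$, and $\mu$ is the Haar probability measure
on any such torus. We put $\|f\|_p=(\int |f|^p d\mu)^{1/p}$ and $\log^+y=\log \max\{1,y\}$.
The Fourier coefficient of $f$ at $\gamma\in \Z^n$ is $\hat{f}(\gamma)$.
For $F$ in $R_n:=\Z[x_1^{\pm 1},\dots ,x_n^{\pm 1}]$, we let $N(F)$ be the number of non-zero terms of $F$
and $L(F)=\sum_{\gamma}|\hat{F}(\gamma)|$ its length.
A finite arithmetic progression is a set $\{a,a+b,\dots ,a+(j-1)b\}\subset \Z^n$ with $b\not=0$ and $j\ge 1$.

\section{Proofs of main theorems}

Throughout this section, $A$ is a non-empty finite subset of $\Z^n$.

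\begin{definition}
\label{short}
We call $A$ {\it $k$-short} if there are non-zero $b_1,\dots ,b_r\in \Z^n$ with $0\le r\le k$ such that
$L\bigl(f_A\prod_{j=1}^r(1-x^{b_j})\bigr)\le k$.
This is the condition in Theorem \ref{main} (d).
\end{definition}

\begin{definition}
\label{cyclotomic}
A rational function in $\mbb{C}(u_1,\dots ,u_d)$ has {\it cyclotomic poles} if it is
a Laurent polynomial divided by a product of binomials $u^c-\zeta$,
where $0\not=c\in \Z^d$ and $\zeta$ is a root of unity.
Up to units, the irreducible factors of such a product are binomials of the same form with $c$ primitive.
\end{definition}

Both main theorems are deduced from the next statement.

\begin{theorem}
\label{key}
There is an absolute constant $C_0\ge 1$ with the following property.
Suppose $m^+(f_A)\le T$ and put $l=\lceil \exp (C_0e^{32T})\rceil$.
Then there are non-zero $b_1,\dots ,b_r\in \Z^n$ with $0\le r<l$ such that
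$$
L\Bigl(f_A\prod_{j=1}^r(1-x^{b_j})\Bigr)\le l^{2l^2}.
$$
\end{theorem}

\subsection{Proof of Theorem \ref{key}}

We need three lemmas. The first one provides the set of exponents.
For a function $w$ on $\Z^n$ and a finite set $S\subset \Z^n$, we write
$w(S)=\sum_{a\in S}w(a)$ and $w_S(\nu)=w(\nu-S)$.

\begin{lemma}
\label{Folner}
Let $0<\varepsilon\le 1$ and let $w\colon \Z^n\to [0,\infty)$ satisfy $\sum_{\gamma}w(\gamma)\le 2$.
Then there is a non-empty set $S\subset \Z^n$ with $|S|\le \exp (810\,\varepsilon^{-4})$ such that
$w_S(\nu)>\varepsilon$ holds for at most $\frac{3}{2}|S|$ elements $\nu\in \Z^n$.
\end{lemma}

\begin{proof}
Put $J=\lceil 2/\varepsilon\rceil\le 3/\varepsilon$ and $t=25J^4$.
Since $\log t\le \sqrt{t}$ and $25\log (3/2)>10$, we have
\begin{equation}
\label{size}
t^{2J^2}\le \exp (10J^4)<(3/2)^t.
\end{equation}
We choose $\nu_1,\nu_2,\ldots \in \Z^n$ one at a time. Once $\nu_1,\dots ,\nu_j$ are chosen, we set
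$$
\Pi_j(m)=\Bigl\{\sum_{i=1}^j m_i\nu_i \Bigm| m_i\in \Z,\ |m_i|\le m\Bigr\},\qquad X_j=\Pi_j(t^j).
$$
In particular $\Pi_0(m)=X_0=\{0\}$.

Suppose $0\le j<J$. We have $|\Pi_j(0)|=1$ and $|\Pi_j(t^{j+1})|\le (3t^J)^J\le t^{2J^2}$.
By \eqref{size}, there is an integer $0\le i<t$ with
$|\Pi_j((i+1)t^j)|\le \frac{3}{2}|\Pi_j(it^j)|$.
Put $S=\Pi_j(it^j)$. Then
$$
|S+X_j|\le \tfrac{3}{2}|S|,\qquad |S|\le \exp (10J^4)\le \exp (810\,\varepsilon^{-4}).
$$
If $w_S\le \varepsilon$ outside $S+X_j$, this $S$ has the required property and we stop.
Otherwise we choose $\nu_{j+1}\notin S+X_j$ with $w(\nu_{j+1}-S)>\varepsilon$.
The sets $X_j$ and $\nu_{j+1}-S$ are disjoint and both lie in $X_{j+1}$.
Hence $w(X_{j+1})>w(X_j)+\varepsilon$.

If we did not stop at any $j<J$, we would get $w(X_J)>J\varepsilon\ge 2$, which is impossible.
\end{proof}

In the next lemma we use Vaaler's cube slicing theorem \cite{Va}:
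the intersection of the cube $[-1,1]^m$ with a linear subspace of dimension $d$ has
$d$-dimensional volume at least $2^d$.
Thus, if $Y$ is a real $m\times d$ matrix of rank $d$, the convex body
$\{z\in \mbb{R}^d\mid \|Yz\|_{\infty}\le 1\}$ has volume at least $2^d\det (Y^{\mathsf T}Y)^{-1/2}$.
By Minkowski's theorem, it contains a non-zero point of $\Z^d$ when $\det (Y^{\mathsf T}Y)<1$.

\begin{lemma}
\label{relation}
There is an absolute constant $C_0\ge 1$ with the following property.
If $f\in R_n$ and $m^+(f)\le T$, then there are $P,Q\in R_n$ with $Q\not=0$ such that
$$
Qf=P,\qquad L(P),\,L(Q)\le \exp (C_0e^{32T}).
$$
\end{lemma}

\begin{proof}
Order $\Z^n$ lexicographically.
Choose a real-valued trigonometric polynomial $v$ with
$\log^+|f|\le v\le \log^+|f|+1$ on $\T^n$.
Since $|f(x^{-1})|=|f(x)|$, we may replace $v$ by $(v(x)+v(x^{-1}))/2$.
Then $\hat{v}(\gamma)=\hat{v}(-\gamma)$ is real for all $\gamma$. Put
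$$
h=\exp \Bigl(-\hat{v}(0)-2\sum_{\gamma>0}\hat{v}(\gamma)x^{\gamma}\Bigr),\qquad g=fh,\qquad c=e^{-T-1}.
$$
Expanding the exponential, we see that $h$ has an absolutely convergent Fourier series with real coefficients,
that $\hat{h}(\gamma)=0$ for $\gamma<0$, and that $\hat{h}(0)=e^{-\hat{v}(0)}\ge c$.
Therefore, if $F\in R_n$ is non-zero and $\nu$ is its smallest exponent, then
\begin{equation}
\label{leading}
|\widehat{hF}(\nu)|=\hat{h}(0)\,|\hat{F}(\nu)|\ge c.
\end{equation}
We also have $|h|=e^{-v}$, so $|g|\le 1$ and $|h|\le 1$.
By Parseval's identity, the function $w=\hat{g}^2+\hat{h}^2$ has sum at most $2$.

Put $K=100c^{-3}$ and $U=4K^2c^{-2}=40000\,c^{-8}$.
Let $S$ be the set given by Lemma \ref{Folner} for $w$ and $\varepsilon=1/U$, and put $s=|S|$.
For $z=(\alpha_a,\beta_a)_{a\in S}\in \Z^{2s}$, we define
$$
Q_z=\sum_{a\in S}\alpha_ax^a,\qquad P_z=\sum_{a\in S}\beta_ax^a,\qquad F_z=Q_zf-P_z.
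$$
Let $\mathcal{N}$ be the set of smallest exponents of the non-zero $F_z$.
Laurent polynomials with distinct smallest exponents are linearly independent, so $|\mathcal{N}|\le 2s$.
For $\nu\in \mathcal{N}$, the expression
$$
\widehat{hF_z}(\nu)=\sum_{a\in S}\bigl(\alpha_a\hat{g}(\nu-a)-\beta_a\hat{h}(\nu-a)\bigr)
$$
is a real linear form in $z$, and the sum of the squares of its coefficients is $w_S(\nu)$.
Let $B$ be the $|\mathcal{N}|\times 2s$ matrix of these forms.
Let $Y$ be the matrix obtained by stacking $K^{-1}I_{2s}$ on top of $2c^{-1}B$.
Hadamard's inequality for positive definite matrices gives
\begin{align*}
\det (Y^{\mathsf T}Y)
&=K^{-4s}\det (I+UB^{\mathsf T}B)=K^{-4s}\det (I+UBB^{\mathsf T})\\
&\le K^{-4s}\prod_{\nu\in \mathcal{N}}\bigl(1+Uw_S(\nu)\bigr).
\end{align*}

The factors with $w_S(\nu)\le \varepsilon$ have product at most $2^{2s}$.
The number $t$ of the other factors is at most $3s/2$, and $\sum_{\nu}w_S(\nu)\le 2s$.
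Suppose $t>0$. By the inequality of arithmetic and geometric means, and because $(1+y/t)^t$ increases with $t$
for fixed $y>0$, the product of these other factors is at most
$$
(1+2sU/t)^t\le (1+4U/3)^{3s/2}\le (2U)^{3s/2}.
$$
The last bound also holds for $t=0$. Since $(2U)^{3/2}=8^{3/2}K^3c^{-3}$ and $4\cdot 8^{3/2}<100$, we obtain
$$
\det (Y^{\mathsf T}Y)\le \bigl(4\cdot 8^{3/2}c^{-3}K^{-1}\bigr)^s<1.
$$

Hence there is a non-zero $z\in \Z^{2s}$ such that $\|z\|_{\infty}\le K$ and
$|\widehat{hF_z}(\nu)|\le c/2$ for all $\nu\in \mathcal{N}$.
By \eqref{leading}, this forces $F_z=0$, that is, $Q_zf=P_z$.
If $Q_z$ were zero then $P_z$ would be zero too, so $Q_z\not=0$.
Both lengths are at most $Ks\le K\exp (810\,U^4)$.
Since $U^4$ is an absolute constant times $e^{32T}$, the lemma follows.
\end{proof}

Kari and Szabados \cite{KS} showed that a bounded integer-valued function on $\Z^n$ which is annihilated
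by a non-zero Laurent polynomial is annihilated by a product of binomials.
The following lemma runs their argument with a non-zero right-hand side and keeps count of the terms.

\begin{lemma}
\label{dilation}
Let $l\ge 2$ be an integer. Suppose that $Qf_A=P$, where $P,Q\in R_n$ have length at most $l$ and $Q\not=0$.
Then there are non-zero $b_1,\dots ,b_r\in \Z^n$ with $0\le r<l$ such that
$L\bigl(f_A\prod_{j=1}^r(1-x^{b_j})\bigr)\le l^{2l^2}$.
\end{lemma}

\begin{proof}
Write $Q=\sum_{i=0}^r\alpha_ix^{\gamma_i}$ with distinct $\gamma_i$ and non-zero $\alpha_i$, so that $r<l$.
For an integer $a\ge 1$, put $Q^{[a]}=\sum_{i=0}^r\alpha_ix^{a\gamma_i}$.
We claim that
\begin{equation}
\label{terms}
N(Q^{[a]}f_A)\le a^l\,l\quad \text{if every prime factor of $a$ exceeds $l$}.
\end{equation}
This is clear for $a=1$. Assume it for $a$, and let $q>l$ be a prime.
The congruence $Q^{[qa]}\equiv (Q^{[a]})^q \bmod q$ gives
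$$
Q^{[qa]}f_A\equiv (Q^{[a]})^{q-1}\cdot Q^{[a]}f_A \mod q.
$$
The right-hand side has at most $q^l\cdot a^l\,l$ terms.
The coefficients of the left-hand side have absolute value at most $l<q$,
so those which are non-zero stay non-zero modulo $q$.
This gives the bound for $qa$, and \eqref{terms} follows by induction.

Put $m=l!$ and $a_j=1+jm$ for $0\le j\le r$.
Then $a_j\le l\cdot l!\le l^l$, and $a_j$ has no prime factor $\le l$.
Define $E_0,\dots ,E_r\in R_n$ by
$$
\prod_{i=1}^r(Z-x^{m\gamma_i})=\sum_{j=0}^rE_jZ^j,
$$
where $Z$ is a variable. We have $\sum_jN(E_j)\le 2^r$ and
$$
\sum_{j=0}^rE_jQ^{[a_j]}
=\sum_{i=0}^r\alpha_ix^{\gamma_i}\sum_{j=0}^rE_j\,(x^{m\gamma_i})^j
=\alpha_0x^{\gamma_0}\prod_{i=1}^r(x^{m\gamma_0}-x^{m\gamma_i}).
$$
The last expression is $\alpha_0$ times a monomial times $\prod_{i=1}^r(1-x^{b_i})$,
where $b_i=m(\gamma_i-\gamma_0)\not=0$.
Multiplying by $f_A$ and using \eqref{terms}, we find that
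$f_A\prod_{i=1}^r(1-x^{b_i})$ has at most $2^rl^{l^2+1}$ terms.
Its coefficients have absolute value at most $2^r$.
Hence its length is at most $4^{l-1}l^{l^2+1}\le l^{l^2+2l-1}\le l^{2l^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Take $C_0$ as in Lemma \ref{relation}. That lemma gives a relation $Qf_A=P$ with $Q\not=0$ and
$L(P),L(Q)\le l$. Lemma \ref{dilation} applied to this relation gives the theorem.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{weak}}

For Theorem \ref{main}, it remains to bound the norms of a $k$-short set.
Estimating the denominator alone would only reach exponents $p<1/k$, because the binomials may have common zeros.
To reach every $p<1$, we use that the coefficients of $f_A$ are bounded.

\begin{proposition}
\label{upper}
If $A$ is $k$-short, then $\|f_A\|_p^p\le C_k(1-p)^{-k}$ for all $0<p<1$,
where $C_k$ depends only on $k$.
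If moreover $|A|\ge 3$, then $\|f_A\|_1\le eC_k(\log |A|)^k$.
\end{proposition}

\begin{proof}
Let $P=f_A\prod_{j=1}^r(1-x^{b_j})$ be as in Definition \ref{short}.
If $r=0$ then $|A|\le k$ and the first assertion is clear, so we suppose $r\ge 1$.
Put $\theta_j(x)=|\arg x^{b_j}|/2\pi\in [0,1/2]$.
Since $b_j\not=0$, this function is uniformly distributed on $[0,1/2]$.
Up to a null set, $\T^n$ is the disjoint union of the cells
$$
B_{\delta}=\{x\in \T^n\mid \delta_j/2<\theta_j(x)\le \delta_j\ \text{for}\ 1\le j\le r\},
$$
where each $\delta_j$ runs through $2^{-1},2^{-2},\dots$. We have
$\mu(B_{\delta})\le \min_j\delta_j\le (\delta_1\cdots \delta_r)^{1/r}$.
We claim that
\begin{equation}
\label{cell}
\int_{B_{\delta}}|f_A|\,d\mu\le 2(6r)^r\sqrt{k}.
\end{equation}

Put $M_j=\lceil 1/(6r\delta_j)\rceil$ and let $G$ be the set of all sums $\sum_jm_jb_j$ with integers
$0\le m_j<M_j$.
For $x\in B_{\delta}$ and $\gamma\in G$, we have
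$|\arg x^{\gamma}|\le 2\pi\sum_j(M_j-1)\delta_j\le \pi/3$.
Hence $|f_G|\ge |G|/2$ on $B_{\delta}$. As $\|f_G\|_2^2=|G|$, it follows that
$$
\mu(B_{\delta})\le 4/|G|.
$$
Next we consider
$$
F=f_A\prod_{j=1}^r(1-x^{M_jb_j})=P\prod_{j=1}^r\bigl(1+x^{b_j}+\cdots +x^{(M_j-1)b_j}\bigr).
$$
The first expression shows that the coefficients of $F$ have absolute value at most $2^r$.
The second shows that $N(F)\le k|G|$. Thus $\|F\|_2\le 2^r(k|G|)^{1/2}$.

We have $M_j\delta_j\le 1/2$. This is clear if $M_j=1$, and otherwise
$M_j\delta_j\le 2(M_j-1)\delta_j\le 1/3$.
So $1/(12r)\le M_j\theta_j\le 1/2$ on $B_{\delta}$, and there
$|1-x^{M_jb_j}|=2\sin (\pi M_j\theta_j)\ge 1/(3r)$.
Therefore $|f_A|\le (3r)^r|F|$ on $B_{\delta}$, and the Cauchy--Schwarz inequality gives \eqref{cell}.

By H\"older's inequality on each cell, we now obtain
$$
\|f_A\|_p^p\le \bigl(2(6r)^r\sqrt{k}\bigr)^p\sum_{\delta}(\delta_1\cdots \delta_r)^{(1-p)/r}
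\le 2(6r)^r\sqrt{k}\,\Bigl(\frac{2r}{1-p}\Bigr)^r,
$$
which proves the first assertion. For the second, take $p=1-1/\log |A|$ in
$\|f_A\|_1\le |A|^{1-p}\|f_A\|_p^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (c) implies (b), and (b) implies (a) since $m^+(f)\le p^{-1}\log (1+\|f\|_p^p)$.
Theorem \ref{key} shows that (a) implies (d) with $k=l^{2l^2}\le \exp (2l^3)$, which has the stated size.
Finally, (d) implies (c) by Proposition \ref{upper}.
\end{proof}

We turn to Theorem \ref{weak}. As in the theory of lacunary polynomials (cf.\ \cite{Sc}),
we regard the monomials of a short expression as independent variables.
This leads to one fixed rational function, to which the next lemma applies.

\begin{lemma}
\label{poles}
Let $R\in \mbb{C}(u_1,\dots ,u_d)$ have cyclotomic poles, and suppose that $\|R\|_{1,\infty}<\infty$ on $\T^d$.
Then $R$ is a finite $\mbb{C}$-linear combination of functions $u^{\gamma}$ and $u^{\gamma}/(1-u^c)$
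with $\gamma,c\in \Z^d$ and $c\not=0$.
\end{lemma}

\begin{proof}
First let $R$ be any function with cyclotomic poles which is not a Laurent polynomial.
Choose an irreducible factor of its reduced denominator, and let $m\ge 1$ be its multiplicity.
After an automorphism of $\Z^d$, which preserves $\mu$, this factor is $u_1-\zeta$.
Write $u=(u_1,y)$, and let $\rho(y)$ be the restriction of $(u_1-\zeta)^mR$ to $u_1=\zeta$.
The other factors of the denominator restrict to non-zero constants or to constant multiples of binomials
as in Definition \ref{cyclotomic}.
Hence $\rho$ is a non-zero function of $d-1$ variables with cyclotomic poles.

For almost every $y\in \T^{d-1}$, we have
$|R(\zeta e^{2\pi i\theta},y)|\sim |\rho(y)|\,|2\pi\theta|^{-m}$ as $\theta\to 0$.
By Fubini's theorem and Fatou's lemma,
\begin{equation}
\label{Fatou}
\liminf_{\lambda\to \infty}\lambda^{1/m}\mu\{|R|>\lambda\}\ge \frac{1}{\pi}\int |\rho|^{1/m}d\mu>0.
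\end{equation}
An integrable function $R$ satisfies $\lambda\,\mu\{|R|>\lambda\}\to 0$.
So \eqref{Fatou} shows that an integrable function with cyclotomic poles is a Laurent polynomial.

Now assume $\|R\|_{1,\infty}<\infty$. Then \eqref{Fatou} shows that $m=1$ and that $\rho$ is integrable.
By what we have just seen, $\rho$ is a Laurent polynomial.
The function $\rho/(u_1-\zeta)$ has finite weak $L^1$ norm.
It also has the required form, because $u_1-\zeta$ divides $1-u_1^a$ when $\zeta^a=1$.
The difference $R-\rho/(u_1-\zeta)$ satisfies the hypotheses of the lemma,
and its reduced denominator has one irreducible factor fewer.
We conclude by induction on the number of these factors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
If $D$ is a progression with difference $b$, then $|f_D|\le 2/|1-x^b|$, which gives
$\mu\{|f_D|>\lambda\}\le 1/\lambda$.
A signed sum of $t$ such functions can exceed $\lambda$ in modulus only where one of them exceeds $\lambda/t$.
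This proves the converse part.

Suppose that the first part fails for some $M$.
Then there are sets $A_i\subset \Z^{n_i}$ with $\|f_{A_i}\|_{1,\infty}\le M$ for which
the number of progressions needed tends to infinity.
We have
$$
m^+(f_{A_i})=\int_1^{\infty}\mu\{|f_{A_i}|>\lambda\}\,\frac{d\lambda}{\lambda}\le M.
$$
By Theorem \ref{key}, all $A_i$ are $k$-short for a single $k$.

\medskip
\noindent
{\bf Passage to a fixed rational function : }
A homomorphism $\phi\colon \Z^d\to \Z^n$ induces a map of Laurent polynomial rings,
$u^{\gamma}\mapsto x^{\phi(\gamma)}$, which we also call $\phi$.
Along a subsequence, we can find $d\ge 0$, elements $P$ and $Q=\prod_{j=1}^r(1-u^{b_j})$ of $R_d$
independent of $i$, and homomorphisms $\phi_i\colon \Z^d\to \Z^{n_i}$ such that
\begin{equation}
\label{model}
\phi_i(Q)\not=0,\qquad \phi_i(Q)f_{A_i}=\phi_i(P).
\end{equation}
Indeed, we may assume that $r$, $t$ and the signs in Theorem \ref{main} (d) do not depend on $i$,
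and use one variable for each monomial.

Among all such subsequences and data, choose one with $d$ minimal.
Then each non-zero $b\in \Z^d$ satisfies $\phi_i(b)\not=0$ for all large $i$.
Otherwise infinitely many $\phi_i$ would factor through $\Z^d/(\mbb{Q}b\cap \Z^d)\simeq \Z^{d-1}$,
and \eqref{model} would hold with a smaller $d$.

Let $\mu_i$ be the image of $\mu$ under the map $\T^{n_i}\to \T^d$ dual to $\phi_i$.
For $b\not=0$, we have $\int u^bd\mu_i=0$ for large $i$. Hence $\mu_i$ converges weakly to $\mu$.
Put $R=P/Q$. The set $\Omega_{\lambda}=\{u\in \T^d\mid Q(u)\not=0,\ |R(u)|>\lambda\}$ is open,
so \eqref{model} gives
$$
\mu(\Omega_{\lambda})\le \liminf_i\mu_i(\Omega_{\lambda})
\le \liminf_i\mu\{|f_{A_i}|>\lambda\}\le M/\lambda.
$$
By Lemma \ref{poles}, we have $R=\sum_{j=1}^m\kappa_jR_j$,
where $\kappa_j\in \mbb{C}$ and each $R_j$ has the form $u^{\gamma}$ or $u^{\gamma}/(1-u^c)$ with $c\not=0$.

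\medskip
\noindent
{\bf Construction of the progressions : }
Take $i$ so large that $\phi_i(c)\not=0$ for all these $c$.
Applying $\phi_i$, we write $f_{A_i}$ as a linear combination, with the same coefficients $\kappa_j$,
of functions $x^a$ and $x^a/(1-x^b)$ with $b\not=0$.
Choose a linear form $\Lambda\colon \Z^{n_i}\to \Z$ which vanishes at none of these $b$.
Using $1/(1-x^b)=-x^{-b}/(1-x^{-b})$ and changing the signs of some $\kappa_j$,
we may assume that every $\Lambda(b)$ is positive.

We expand the fractions as geometric series. This is valid in the ring of formal series which have only finitely
many terms in each half-space $\{\Lambda\le y\}$.
Restricting the coefficients to such a half-space containing $A_i$, we get
$$
1_{A_i}=\sum_{j=1}^m\kappa_j1_{D_j},
$$
where each $D_j$ is a finite arithmetic progression or is empty.

For a non-empty $I\subset \{1,\dots ,m\}$, put $D_I=\bigcap_{j\in I}D_j$ and
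$X_I=D_I\smallsetminus \bigcup_{j\notin I}D_j$.
The formula shows that $1_{A_i}$ is constant on each $X_I$ and vanishes outside their union.
So $A_i$ is a disjoint union of some of the $X_I$.
By inclusion and exclusion,
$1_{X_I}=\sum_{I'\supset I}(-1)^{|I'|-|I|}1_{D_{I'}}$,
and each $D_{I'}$ is a finite arithmetic progression or is empty.
Hence $1_{A_i}$ is a signed sum of at most $3^m$ progressions.
As $m$ does not depend on $i$, this contradicts the choice of the $A_i$.
\end{proof}

It remains to prove the lower bounds mentioned after Theorem \ref{main}.
Let $D$ be a finite arithmetic progression and consider its subsets of density at least $\eta$.
Szemer\'edi's theorem \cite{Sz} says that each of them contains an $m$-term progression
once $|D|$ is large in terms of $m$ and $\eta$.
By the theorem of Kelley and Meka \cite{KM}, for $m=3$ it is enough that
$\log |D|\ge C_1(\log (2/\eta))^{C_2}$, where $C_1$ and $C_2$ are absolute constants.

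\begin{proposition}
\label{AP}
{\rm (1)} In the situation of Theorem \ref{key}, there is a finite arithmetic progression $D$ with
$|D|\ge l^{-2l}|A|^{1/l}$ and $|A\cap D|\ge 2^{-l}|D|$.

\noindent
{\rm (2)} Fix $p>0$ and $m\ge 3$. Among sets $A$ with no $m$-term progression,
$\|f_A\|_p$ tends to infinity with $|A|$.
If $m=3$ and $|A|$ is large in terms of $p$, then $\|f_A\|_p\ge c(\log \log |A|)^{1/32}$
for an absolute constant $c>0$.
\end{proposition}

\begin{proof}
(1) If $|A|\le l^{2l^2}$, a single point of $A$ will do, so assume $|A|>l^{2l^2}$.
Put $F_j=f_A\prod_{i\le j}(1-x^{b_i})\not=0$ for $0\le j\le r$.
Since $N(F_0)=|A|$ and $N(F_r)\le l^{2l^2}$, some $j\ge 1$ satisfies
$N(F_{j-1})/N(F_j)\ge l^{-2l}|A|^{1/l}$.

Split the support of $F_{j-1}$ into maximal progressions with difference $b_j$.
The first point of each lies in the support of $F_j$, so there are at most $N(F_j)$ of them.
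One of them therefore has at least $l^{-2l}|A|^{1/l}$ points.
The support of $F_{j-1}$ is covered by $2^{j-1}$ translates of $A$,
so a suitable translate $D$ of this progression satisfies $|A\cap D|\ge 2^{-l}|D|$.

\noindent
(2) Take $T=m^+(f_A)$, so that $e^T\le (1+\|f_A\|_p^p)^{1/p}$.
If $\|f_A\|_p$ is bounded then so is $l$, and (1) together with Szemer\'edi's theorem bounds $|A|$.
For $m=3$, the bound of Kelley and Meka gives $\log |A|\le l^{O(1)}$.
Hence $\log \log |A|\ll \log l\ll e^{32T}$, which gives the last assertion.
\end{proof}

\begin{remark}
\label{examples}
(1) Theorem \ref{main} covers more sets than Theorem \ref{weak} does, already for $n=1$.
For $M\ge N\ge 2$, the set $A=\{a+Mb\mid 0\le a,b<N\}$ is $4$-short, because
$f_A(1-x)(1-x^M)=(1-x^N)(1-x^{MN})$.
As $M\to \infty$, the norm $\|f_A\|_1$ tends to $\|1+x+\cdots +x^{N-1}\|_1^2\gg (\log N)^2$.
So these sets lie outside the range of the inverse Littlewood theorem.
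Since $\|f_A\|_1\le 1+\|f_A\|_{1,\infty}\log |A|$, their weak $L^1$ norms are unbounded.

\noindent
(2) Theorem \ref{main} does not extend to $p=0$, that is, to the Mahler measure $\exp \int \log |f_A|\,d\mu$.
Let $A$ be the set of integers in $[0,3^j)$ whose ternary digits are all $0$ or $1$.
Then $f_A=\prod_{i=0}^{j-1}(1+x^{3^i})$ has Mahler measure $1$.
But $A$ has no three-term progression, so Proposition \ref{AP} shows that
$\|f_A\|_p\to \infty$ as $j\to \infty$ for every $p>0$.
\end{remark}

\end{document}
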